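\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand\R{\mathbb R}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\eps{\varepsilon}

\title{Classification and selection of blow-up profiles\\ for a diffusion-attraction problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study radially decreasing solutions of the parabolic-elliptic Keller--Segel system in a ball of dimension $d\ge3$. For every initial state, and for almost every temperature at which blow-up occurs, the singularity is self-similar with the explicit profile of Brenner et al. For solutions that are monotone in time there is no exceptional temperature. We also find all nonconstant decreasing profiles. For $3\le d\le9$ there is exactly one with each number of intersections with the singular solution, and it is nondegenerate. For $d\ge10$ there is only the explicit one. Radial profiles that are not monotone exist if and only if $d=3$.
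\end{abstract}

\section{Introduction}

Let $\Omega$ be the unit ball of $\R^d$, $d\ge3$, and let $\chi_d$ be its volume. This paper concerns the system
\begin{equation}\label{KS}
\begin{aligned}
&n_t=\operatorname{div}(\Theta\nabla n+n\nabla\phi),\qquad \Delta\phi=n &&\text{in }\Omega,\\
&(\Theta\nabla n+n\nabla\phi)\cdot\vec\nu=0,\qquad \phi=0&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
with a radial initial density $n_0\ge0$ of mass one. It describes self-gravitating Brownian particles at temperature $\Theta>0$, and it is also a basic model of chemotaxis. At low temperature the solution blows up at the origin in finite time.

Self-similar singularities were found by Herrero, Medina and Vel\'azquez \cite{HMV} and by Brenner et al.\ \cite{B}. In every dimension there are a constant profile and an explicit profile $\varphi_1$. For $d\le9$ there are infinitely many others (see also \cite{NWZ}), and the formal and numerical work in \cite{B} suggests that they are labelled by the number of their intersections with the singular steady state.

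Guerra and Peletier \cite[Theorem 2.1]{GP} proved convergence to a self-similar solution for radially decreasing data under three further hypotheses: monotonicity in time, a bound on $\Theta$, and an intersection condition. They showed that the limit meets the singular steady state once, but did not identify it. Later work has gone in two directions.
\begin{enumerate}
\item[(a)] \emph{General decreasing data.} For $d\le9$ blow-up is of type I \cite{MS2}, and type I blow-up is asymptotically self-similar \cite{GMS}. The final profile was studied in \cite{SW,BZ}. Chabi and Souplet \cite{CS} extended the first two results to the ball, excluded the constant profile, and obtained convergence in a full neighbourhood of the singular point. These results do not say which profile occurs. For $d\ge10$, whether monotonicity in time implies type I blow-up is listed as open in \cite[Remark 3.1(ii)]{CS}.
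\item[(b)] \emph{Data near a given profile.} The profile $\varphi_1$ is stable for $d=3$ \cite{GS,CZ,LZ}, and for $d\ge4$ under a spectral hypothesis \cite{CZ}. The spectrum at highly excited profiles in $d=3$ was determined in \cite{LSZ}, where the classification of radial profiles is recorded as open.
\end{enumerate}

Our results are of two kinds. First, we determine the profile that is selected. In every dimension, with none of the three hypotheses of \cite{GP}, it is $\varphi_1$ for almost every $\Theta$ that leads to blow-up. Under the first hypothesis alone, or the other two alone, it is always $\varphi_1$. Secondly, we list all the profiles that a decreasing solution could have, and for $d\ge4$ all radial profiles.

Section \ref{s:main} states the theorems and Section \ref{s:disc} discusses their scope. Sections \ref{s:prel}--\ref{s:comp} develop the tools, and Section \ref{s:proofs} combines them. The appendices contain an amplitude estimate, the analysis of non-monotone profiles, and the linear stability result.

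\section{Precise statements of main results}\label{s:main}

As in \cite{B,GP}, we use the average density $b(r,t)=r^{-d}\int_{|y|<r}n\,dy$ and divide time by $\chi_d$. Then \eqref{KS} becomes
\begin{equation}\label{beq}
b_t=\chi_d\Theta\Big(b_{rr}+\frac{d+1}rb_r\Big)+\frac1d\,rbb_r+b^2,\qquad b_r(0,t)=0,\quad b(1,t)=1,\quad b(\cdot,0)=b_0 .
\end{equation}
We always assume that
\begin{equation}\label{H}
b_0\in C^2([0,1]),\quad (b_0)_r(0)=0,\quad b_0(1)=1,\quad b_0+\frac rd(b_0)_r\ge0,\quad (b_0)_r\le0 .
\end{equation}
The fourth condition says that $n_0\ge0$, and the fifth holds if $n_0$ is nonincreasing. Let $T$ be the maximal existence time. If $T<\infty$, blow-up is of \emph{type I} when $(T-t)b(0,t)$ is bounded.

A \emph{profile} is a positive solution on $[0,\infty)$ of
\begin{equation}\label{prof}
\varphi_{\eta\eta}+\frac{d+1}\eta\varphi_\eta+\frac1d\eta\varphi\varphi_\eta-\frac12\eta\varphi_\eta+\varphi^2-\varphi=0,\qquad\varphi_\eta(0)=0 .
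\end{equation}
We call it \emph{decreasing} if it is nonincreasing and not constant. The constant profile, the explicit profile and the singular solution are
\[
\varphi^*=1,\qquad \varphi_1(\eta)=\frac{2d}{d-2+\eta^2/2},\qquad\varphi_S(\eta)=\frac{2d}{\eta^2}.
\]
We say that $b$ \emph{blows up with profile $\varphi$} if
\begin{equation}\label{conv}
b(r,t)=\frac{1+o(1)}{T-t}\,\varphi\bigg(\frac r{\sqrt{\chi_d\Theta(T-t)}}\bigg)\qquad\text{as }(r,t)\to(0,T).
\end{equation}

\begin{theorem}\label{t:main}
Let $d\ge3$ and let $b_0$ satisfy \eqref{H}. For Lebesgue-almost every $\Theta>0$ such that $T<\infty$, the solution blows up with profile $\varphi_1$. In particular,
\[
\lim_{t\to T}(T-t)b(0,t)=\frac{2d}{d-2},\qquad\lim_{r\to0}r^2b(r,T)=4d\chi_d\Theta .
\]
The same conclusion holds for every $\Theta$ such that $T<\infty$ and one of the following is true:
\begin{enumerate}
\item[(i)] $\chi_d\Theta\big((b_0)_{rr}+\frac{d+1}r(b_0)_r\big)+\frac1drb_0(b_0)_r+b_0^2\ge0$ on $(0,1)$;
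\item[(ii)] $\Theta\le1/(4d\chi_d)$, and $b_0$ intersects $T^{-1}\varphi_1(r/\sqrt{\chi_d\Theta T})$ once.
\end{enumerate}
\end{theorem}

Theorem 2.1 of \cite{GP} assumes both (i) and (ii). The next two theorems describe what can happen at an exceptional temperature.

\begin{theorem}\label{t:class}
\begin{enumerate}
\item[(i)] Let $3\le d\le9$. For each $j\ge1$ there is exactly one decreasing profile $\varphi_j$ with $j$ intersections with $\varphi_S$. There are no other decreasing profiles, and $\varphi_1(0)<\varphi_2(0)<\dots\to\infty$.
\item[(ii)] If $d\ge10$, the only decreasing profile is $\varphi_1$.
\item[(iii)] If $d\ge4$, every profile other than $\varphi^*$ is decreasing.
\item[(iv)] If $d=3$, there is a profile with $\varphi(0)<1$ that intersects $\varphi_S$ once and is $O(\eta^{-2})$ at infinity. It is not monotone.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:all}
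Let $b_0$ satisfy \eqref{H} and let $T<\infty$. If $3\le d\le9$, then $b$ blows up with profile $\varphi_j$ for some $j$, and $b_t(\cdot,t)$ has at least $j-1$ sign changes for every $t\in(0,T)$. If $d\ge10$ and blow-up is of type I, then $b$ blows up with profile $\varphi_1$.
\end{theorem}

Finally, let $\mathcal A_j$ be the linearization of the left-hand side of \eqref{prof} at $\varphi_j$. It is self-adjoint in $L^2(0,\infty)$ with the weight $\eta^{d+1}\exp(-\eta^2/4+\frac1d\int_0^\eta y\varphi_j(y)\,dy)$, and it has compact resolvent.

\begin{theorem}\label{t:spec}
Let $3\le d\le 9$ and $j\ge1$, or $d\ge10$ and $j=1$. Then $\mathcal A_j$ has exactly $j$ eigenvalues in $[0,\infty)$. The smallest of them is $1$, which corresponds to a change of the blow-up time.
\end{theorem}

We outline the proofs. The scale-invariant function $q=d\,r^{-1}(1/b)_r$ solves an equation with a reaction term proportional to $q(1-2q)$, and the two equilibria $q=0$ and $q=1/2$ are $\varphi^*$ and $\varphi_1$. A convex function of $q$ is a barrier that bounds positive solutions of the linearized equation below by $cb^2$. We apply this to $b_t$ and to the derivative of $b$ with respect to the parameter. Exceptional parameters are rare because the time needed to reach a given height is a monotone function of the parameter.

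For the classification we shoot from $\eta=0$. An invariant cone for two Wronskians shows that the number of oscillations goes up by exactly one whenever $\varphi(0)$ passes a decreasing profile.

\section{Discussion}\label{s:disc}

Some monotonicity in space is needed for a result like Theorem \ref{t:main}: on $\R^d$, collapse along a shrinking sphere occurs for an open set of radial data \cite{CGMN}. Type II solutions of another kind exist for $d\ge11$ \cite{MS1}. Our theorem shows that along the family obtained by varying $\Theta$, type II blow-up of decreasing solutions is confined to a null set. Matano and Merle \cite{MM} proved a genericity theorem in this spirit for the supercritical semilinear heat equation, by a different method.

For $d\ge4$, Theorem \ref{t:class} is a complete classification of radial profiles. It confirms the description of the sets $\mathcal S_k$ proposed in \cite{B} and \cite[Section 4.2]{GP}. The additional profile with $\varphi(0)<1$ conjectured in \cite{GP} exists for $d=3$, where it was seen numerically in \cite{B}, and does not exist for $d\ge4$. We do not determine how many non-monotone profiles there are for $d=3$. They cannot arise from data satisfying \eqref{H}.

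Theorem \ref{t:spec} with $j=1$ is the hypothesis $N_0=1$ of \cite[Theorem 1.1]{CZ}. The radial stability of $\varphi_1$ stated there therefore holds in all dimensions. For the profiles $\varphi_j$, Theorem \ref{t:spec} also proves the conjecture of \cite{CZ} that $0$ is not an eigenvalue. It was known for $d=3$ with $j=1$ \cite{GS}, and for the highly excited profiles treated in \cite{LSZ}.

\section{Preliminaries}\label{s:prel}

Throughout, $k=d/2$ and $\kappa=k-1\ge1/2$. We put $\lambda=1/(\chi_d\Theta)$ and replace $b(r,t)$ by $\lambda b(r,\lambda t)$. Writing $\Delta$ for the radial Laplacian of $\R^{d+2}$, we obtain
\begin{equation}\label{b1}
b_t=\Delta b+\tfrac1drbb_r+b^2,\qquad b(1,t)=\lambda,\qquad b(\cdot,0)=\lambda b_0 .
\end{equation}
We still call the blow-up time $T$, and we assume $T<\infty$. The linearized equation is
\begin{equation}\label{lin}
V_t=\Delta V+\tfrac1drbV_r+\big(2b+\tfrac1drb_r\big)V .
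\end{equation}

\subsection{Estimates}

The maximum principle gives, for $t>0$ (see \cite[Lemmas 4.1--4.3]{GP}),
\[
b+\tfrac rdb_r\ge0,\qquad b_r/r<0\ \text{ on }[0,1],\qquad b_t(0,t)\le b(0,t)^2,\qquad (T-t)b(0,t)\ge1 .
\]
Since $\lambda\le b\le\lambda r^{-d}$, the solution extends smoothly to $(0,1]\times(0,T]$. We recall the zero number theorem.

\begin{lemma}[\cite{A,CP}]\label{l:zero}
Let $V$ be a smooth radial solution of $V_t=\Delta V+\alpha rV_r+\beta V$ on $[0,r_0]\times(t_1,t_2)$, with smooth radial coefficients. Suppose that $V(r_0,t)$ never vanishes, or that $V(r_0,t)=0$ and $V(\cdot,t)\not\equiv0$ for all $t$. Then the number of zeros of $V(\cdot,t)$ is finite and nonincreasing. It drops whenever there is a multiple zero, and a zero at $r=0$ counts as multiple.
\end{lemma}

(The first-order term is removed by an exponential factor, as in \cite[Section 6.2]{GP}.) In particular, all zeros are simple for $t$ near $t_2$. Also, a solution on $[0,\infty)\times\R$ that vanishes at $r=0$ for all times is identically zero. The lemma applies to $b-2d/r^2$ as well, since this function is negative near $r=0$.

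Set
\[
s=\frac{r^2}{2d},\qquad v=\frac1b,\qquad q=v_s,\qquad G=sb .
\]
Then $0<Gq\le k$ for $s>0$, and $G_s=b(1-Gq)$. Equation \eqref{b1} and its $s$-derivative read
\begin{align}
kv_t&=sq_s+(k+1)q+Gq(1-2q)-k,\label{veq}\\
kq_t&=sq_{ss}+\big(k+2+G(1-4q)\big)q_s+G_s\,q(1-2q).\label{qeq}
\end{align}
Fix $t_0\in(0,T)$. For nonincreasing $n_0$ the next estimate is due to Souplet and Winkler \cite{SW}.

\begin{lemma}\label{l:q}
There is $\eps\in(0,\frac12)$ such that $q>\eps$ and $G<1/\eps$ for $0\le r\le1$, $t_0\le t<T$.
\end{lemma}

\begin{proof}
Since $b_t\ge\Delta b$, comparison with the heat equation and Hopf's lemma bound $-b_r(1,t)$ below on $[t_0,T)$. So we may choose $\eps\in(0,\frac12)$ with $q>\eps$ on the parabolic boundary. As long as $q\ge\eps$ we have $v>\eps s$, that is, $G<1/\eps$. At a first point where $q=\eps$ we thus have $G_s>0$. Then \eqref{qeq} gives $q_t>0$ there, which is impossible.
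\end{proof}

The next lemma replaces the argument of Friedman and McLeod \cite{FM}, which fails here because $b^2$ is a subsolution of \eqref{lin} only where $q\ge1/2$.

\begin{lemma}\label{l:V}
Let $V$ solve \eqref{lin} for $0\le r\le\frac12$, $t_0\le t<T$, and have a positive lower bound on the parabolic boundary of this set. Then $V\ge cb^2$ on this set for some $c>0$.
\end{lemma}

\begin{proof}
By the maximum principle, $|b_t|\le CV$. Linearizing \eqref{veq}, we see that $\zeta=V/b^2$ solves
\[
\cM\zeta:=k\zeta_t-s\zeta_{ss}-\big(k+1+G(1-4q)\big)\zeta_s+bGq(1-2q)\zeta=0 .
\]
Let $H(q)=\cosh\big(N(\frac12-q)_+\big)$, with $N$ so large that $(N\kappa\eps/2)^2>k^2N+k/\eps$. Choose $\delta>0$ so that $kC\delta H(0)\le\kappa\eps/2$ and $\zeta>\delta e^{-t}H(q)$ on the parabolic boundary. Suppose that $\zeta-\delta e^{-t}H(q)$ has a first zero.

If $q\ge\frac12$ at that point, it is also a first zero of $\zeta-\delta e^{-t}$. This is impossible, because $\cM e^{-t}<0$ there.

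If $q<\frac12$ at that point, then \eqref{veq} gives
\[
sq_s=(k-Gq)(1-2q)+\kappa q-kb_t/b^2\ge\kappa\eps/2 .
\]
In particular $s>0$. By \eqref{qeq},
\begin{align*}
s\cM H(q)&=H'(q)\big[sq_s+Gq(1-Gq)(1-2q)\big]-H''(q)(sq_s)^2+G^2q(1-2q)H(q)\\
&\le\big[k^2N-(N\kappa\eps/2)^2+k/\eps\big]H(q)<0 .
\end{align*}
Hence $\cM(\zeta-\delta e^{-t}H(q))>0$ at a first zero, which is again impossible.
\end{proof}

\subsection{The steady state equation}\label{ss:ode}

Let $\varphi$ solve \eqref{prof} with $\varphi(0)=a>0$. It is a smooth function of $a$ and $s=\eta^2/(2d)$. We put $z=ks=\eta^2/4$ and $x=\log z$, and from now on a prime denotes $d/dx$. The function $G=s\varphi=\varphi/\varphi_S$ satisfies
\begin{equation}\label{G}
G''+(\kappa+Y-z)G'+\kappa GY=0,\qquad Y:=G-1 .
\end{equation}
While $G>0$, we define
\[
P=G',\quad p=\frac PG,\quad q=\Big(\frac1\varphi\Big)_s=\frac{1-p}G,\quad u=G(2q-1)=1-2p-Y,
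\]
and where $P\neq0$ we also define
\[
w=Y/p,\qquad f=\kappa(1+w)-z .
\]
Direct computation from \eqref{G} gives
\begin{gather}
p'=zp-(p+\kappa)(p+Y),\qquad P'=-(f+Y)P,\label{pP}\\
w'=1+\kappa w(1+w)+Y(2+w)-zw=1+2Y+w(f+Y),\label{w}\\
u'=p(2f-u),\qquad f'=(\kappa w+1)f-\kappa wu,\label{uf}
\end{gather}
and the self-similar form of \eqref{qeq} is
\begin{equation}\label{q}
(\omega q')'=\omega Pq(2q-1),\qquad\omega'/\omega=k+1-z+G(1-4q),\quad\omega>0 .
\end{equation}
As $x\to-\infty$ we have $\omega q'\to0$ and $q\to k(1-1/a)/(k+1)$. This limit is $0$ for $a=1$, and it is $\frac12$ for $a=a_1:=\varphi_1(0)$. Along $\varphi_1$ we have $q\equiv\frac12$ and $u\equiv f\equiv0$.

The function $\Xi=P+(\kappa-1-z)G+G^2/2$ satisfies $\Xi'=-\kappa GY-zG\le\kappa/4$. Hence a positive solution cannot blow up at finite $x$. Either $\varphi$ is a profile, or $G$ reaches zero with $P<0$.

The zeros of $Y$ and of $P$ are simple. The orbit $(Y,P)$ starts in the first of the quadrants
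\[
\mathrm{I}:\ Y<0<P,\qquad\mathrm{II}:\ Y,P>0,\qquad\mathrm{III}:\ P<0<Y,\qquad\mathrm{IV}:\ Y,P<0,
\]
and visits them in cyclic order. It cannot stay in I or III for all large $x$, since there $Y$ is bounded and $P'/P\ge z-\kappa-Y$. Moreover,
\begin{equation}\label{IV}
\text{every profile satisfies }f+Y\ge0\text{ in IV.}
\end{equation}
Indeed, at a zero of $f+Y$ in IV we have $(f+Y)'=(2\kappa-1)Y-\kappa w+P<0$. So a negative value of $f+Y$ would persist, $|P|$ would increase, and $G$ would reach zero.

\begin{lemma}\label{l:kpp}
Suppose that $P>0$ at some point.
\begin{enumerate}
\item[(a)] If $q\ge\frac12$ and $q'>0$ there, then $P$ has a later zero, and $q'>0$ up to the first such zero.
\item[(b)] If $0<q\le\frac12$ and $q'<0$ there, then $q$ later changes sign, and $P>0>q'$ up to and including that point.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{q}, $\omega q'$ increases while $P>0$. If $P>0$ forever, then $Gq<1$, so the increasing functions $G$ and $q$ are bounded. Then $\omega\to0$ and $q'\to\infty$, which is absurd.

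(b) Now $\omega q'$ decreases while $P,q>0$. The function $p=1-Gq$ cannot reach zero meanwhile, because we would have $p'=-Gq'>0$ there. Suppose that $q>0$ forever. If $G\ge z$ for all large $x$, then $\Xi\le-kz^2/2+O(z)$, contrary to $\Xi\ge-(z+1-\kappa)^2/2$. So the decreasing function $G/z=\varphi/k$ has a limit below $1$. Then $\omega\to0$ and $q'\to-\infty$, which is absurd.
\end{proof}

By (b), a decreasing profile has $a\ge a_1$. For $a>a_1$, let $X(a)\le\infty$ be the first zero of $G$ or $u$. Before $X(a)$ we have $0<G<2$ and $2P<1-Y^2$.

Suppose that $X(a)<\infty$ and $G>0$ there. At this point $p=1-G/2\ge0$ and $0\ge u'=2\kappa(p+Y)-2zp$, which rules out $p=0$. Also $f\ne0$, by uniqueness for the linear system \eqref{uf}. Therefore
\begin{equation}\label{exit}
P>0,\qquad f<0,\qquad u'<0,\qquad q'<0\qquad\text{at }X(a),
\end{equation}
and $\varphi$ is not monotone, by (b). We conclude that \emph{the decreasing profiles are $\varphi_1$ and the solutions with $a>a_1$ and $X(a)=\infty$.}

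\begin{lemma}\label{l:shape}
For a decreasing profile, $Y$ has finitely many zeros $x_1<\dots<x_j$, with $j\ge1$. Write $z_i=e^{x_i}$ and $P_i=|P(x_i)|$.
\begin{enumerate}
\item[(a)] All $z_i\le\kappa$, and $P_i\le\frac12$ for odd $i$. In II and IV we have $f\ge0$ and $f+Y\ge0$, and $|P|$ is nonincreasing.
\item[(b)] $YP>0$ on $(x_j,\infty)$, $P$ has $j-1$ zeros, and $G$ tends to a positive limit. If $a>a_1$, then $j\ge2$.
\item[(c)] On $(-\infty,x_1]$ the function $2p+Y$ is nonincreasing, so it is at least $2P_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $f<0$ at a point where $w\ge0$. Since $u\ge0$, we have $f'\le f$ as long as the orbit stays in its quadrant. It never leaves, because $\kappa w<z$ prevents $P$ from vanishing. Hence $f\to-\infty$ and $|P|$ eventually increases, contrary to $0<G<2$. So $f\ge0$ wherever $w\ge0$, and in particular $z_i\le\kappa$. Together with \eqref{pP} and \eqref{IV}, this proves (a).

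It follows that the zeros are finite in number and that the orbit ends in II or IV. There $f\ge0$ gives $|p|\le\kappa/(z-\kappa)$ for $z>\kappa$, so $\log G$ converges. The remaining claims follow from Lemma \ref{l:kpp}(a) and the identity $2p+Y=1-G(2q-1)$.
\end{proof}

Deleting $z$ from \eqref{G} gives the equation for steady states of the differential equation in \eqref{b1}. Let $G_\infty$ be its solution with $G_\infty\sim s$ as $s\to0$. As $a\to\infty$, the function $\varphi/a$, regarded as a function of $as$, converges smoothly on compact sets to the corresponding steady state. The following facts are classical.

\begin{lemma}\label{l:spiral}
Along $G_\infty$ we have $q>\frac12$ for all $s\ge0$. If $d\le9$, then $Y$ and $P$ have infinitely many zeros.
\end{lemma}

\begin{proof}
The function $N=P+\kappa G$ satisfies $N'=-YN$, so $N>0$ and $G>0$. Since $(Y^2/2+N-\kappa\log N)'=-\kappa Y^2$, the orbit converges to $(Y,P)=(0,0)$. This is a focus when $\kappa<4$. Finally, $q=k/(k+1)$ at $s=0$, and at a zero of $u$ we would have $u'=\kappa G>0$.
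\end{proof}

\section{Convergence}\label{s:conv}

For nonincreasing $n_0$, the two propositions of this section are essentially contained in \cite{CS}, which builds on \cite{GMS,MS2,CFG}. We adapt those arguments to the weaker hypothesis \eqref{H}.

\begin{prop}\label{p:conv}
If blow-up is of type I, then $b$ blows up with a decreasing profile $\varphi$. The function $\hat b(\eta,\tau)=(T-t)b(\eta\sqrt{T-t},t)$, where $\tau=-\log(T-t)$, converges to $\varphi$ locally uniformly with all its derivatives.
\end{prop}

\begin{proof}
By scale invariance, $W=2b+rb_r-2(T-t)b_t$ solves \eqref{lin}, and $\hat b_\tau=-(T-t)W/2$. We claim that for some $r_0\in(0,1]$ we have $W(r_0,t)\ne0$ for all $t$ near $T$. This is clear unless $W(\cdot,T)\equiv0$. In that case $b(r,T)=\lambda/r^2$, and $b_t(1,T)=0$ forces $\lambda=2d$. Then $b-2d/r^2$ vanishes at $r=1$ with slope $W(1,t)$, and the claim follows from Lemma \ref{l:zero}.

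The same lemma now shows that $W(0,t)\ne0$ for $t$ near $T$. So $\hat b(0,\tau)$ is eventually monotone and has a limit $a\ge1$. By parabolic estimates, the time translates of $\hat b$ are precompact in $C^\infty_{\rm loc}$. For any limit, the $\tau$-derivative solves a linear equation and vanishes at $\eta=0$ for all $\tau$, so it is zero. The limit is thus the solution $\varphi$ of \eqref{prof} with $\varphi(0)=a$. It is nonnegative, hence positive, and it is decreasing by Lemma \ref{l:q}.

This proves \eqref{conv} for $r\le K\sqrt{T-t}$, for every $K$. The bound $G<1/\eps$ and rescaled interior estimates give $|G_t|\le C/r^2$ near $(0,T)$. For $r\ge K\sqrt{T-t}$, it follows that $G(r,t)$ differs by at most $C/K^2$ from $G(r,T-r^2/K^2)$, which tends to $(\varphi/\varphi_S)(K)$ as $r\to0$. Since $\varphi/\varphi_S$ has a positive limit at infinity, \eqref{conv} follows on letting $K\to\infty$.
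\end{proof}

\begin{prop}\label{p:I}
If $3\le d\le9$, blow-up is of type I.
\end{prop}

\begin{proof}
For $t$ near $T$ the zeros of $b_t$ are simple, and so $b_t(0,t)>0$. If blow-up is not of type I, there are $t_i\to T$ with $b_t(0,t_i)/M_i^2\to0$, where $M_i=b(0,t_i)$. The solutions $b_i=M_i^{-1}b(r/\sqrt{M_i},t_i+t/M_i)$ are bounded by $2$ for $|t|\le\frac12$. A subsequence converges to a solution $\bar b$ with $\bar b(0,0)=1$ and $\bar b_t(0,0)=0$.

Suppose that $\bar b_t(r_0,0)\ne0$ for some $r_0$. By Lemma \ref{l:zero}, there are two times near $0$ at which $\bar b_t$ has only simple zeros in $[0,r_0]$, and different numbers of them. The same is then true of $\partial_tb_i$ for large $i$. This is impossible, since between these times $\partial_tb_i$ has no multiple zero and no zero at $r_0$.

So $\bar b(\cdot,0)$ is the regular steady state. By Lemma \ref{l:spiral}, the number of zeros of $b(\cdot,t_i)-2d/r^2$ is unbounded, contrary to Lemma \ref{l:zero}.
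\end{proof}

\section{Comparison results}\label{s:comp}

\subsection{The variational equation}

Fix a decreasing profile with $j$ intersections with $\varphi_S$. The function $\psi=\partial G/\partial a$ satisfies $\psi\sim s$ as $x\to-\infty$, and
\[
\cL\psi:=\psi''+(\kappa+Y-z)\psi'+\big(P+\kappa(1+2Y)\big)\psi=0 .
\]
Let $\rho>0$ solve $\rho'=(\kappa+Y-z)\rho$. It is $O(z^{\kappa-1})$ as $x\to-\infty$, and it decays faster than any exponential as $x\to\infty$.

\begin{prop}\label{p:key}
Suppose that $d\le9$ or $j=1$. Then $\psi$ has exactly $j$ zeros, and there is $c_0>0$ such that
\begin{equation}\label{grow}
\psi(x)/Y(x)\le-c_0\int_0^x\rho^{-1}\qquad\text{for large }x.
\end{equation}
\end{prop}

\begin{proof}
\textbf{1. An invariant cone.} Put $h=GY$ and $\Lambda=2P+h=G(2p+Y)$. From \eqref{G},
\[
\cL P=zP,\qquad\cL h=\Lambda P,\qquad\cL Y=Y(P+\kappa Y).
\]
As in uniqueness proofs for ground states \cite{K}, we compare $\psi$ with two test functions. Let
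\[
A=\rho(\psi P'-\psi'P),\qquad B=\rho(\psi h'-\psi'h),\qquad E=Ph'-P'h .
\]
Then $A$, $B$ and $\rho E$ vanish at $-\infty$, and
\begin{equation}\label{AB}
A'=z\rho P\psi,\qquad B'=(\Lambda/z)A',\qquad\rho E\psi=BP-Ah .
\end{equation}
Since $w=h/P$, we have $E=P^2w'$ where $P\ne0$. At zeros of $P$ we have $E=\kappa h^2>0$.

Given a function $\sigma$, put $C=zB-\sigma A$. Where $E>0$, \eqref{AB} gives
\begin{align*}
A'&=\frac{\sigma P^2-zPh}E\,A+\frac{P^2}E\,C,\\
C'&=\Big[\sigma-\sigma'-(\sigma-\Lambda)\frac{\sigma P^2-zPh}E\Big]A+\Big[1-(\sigma-\Lambda)\frac{P^2}E\Big]C .
\end{align*}
This system is cooperative on an interval if, at the points where $P\ne0$,
\begin{equation}\label{coop}
w'>0\qquad\text{and}\qquad(\sigma-\sigma')w'\ge(\sigma-\Lambda)(\sigma-zw).
\end{equation}
On such an interval the inequalities $A>0$, $C>0$ propagate to the right. They also survive a downward jump of $\sigma$.

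Write $J=w'+zw=1+\kappa w(1+w)+Y(2+w)$. For a constant $c$, the second inequality in \eqref{coop} becomes
\begin{align}
\big(c-2P+Y(1-Y)\big)\big(1-c+\kappa w(1+w)+Yw\big)+hw'&\ge0&&\text{if }\sigma=c+2Y,\label{c1}\\
c(J+\Lambda-c)-\Lambda zw&\ge0&&\text{if }\sigma=c.\label{c2}
\end{align}

\textbf{2. Propagation.} We show that for every odd $i\le j$,
\begin{equation}\label{ind}
A>0\ \text{ on }(-\infty,x_i],\qquad zB>2P_iA\ \text{ at }x_i .
\end{equation}
On $(-\infty,x_1]$ take $\sigma=\Lambda$. By Lemma \ref{l:shape}(c), the function $\Lambda/z=\varphi\,(2p+Y)/k$ is positive and has negative derivative. Also $(\rho E)'=\rho P(\Lambda P-zh)>0$. So \eqref{coop} holds. Near $-\infty$ we have $A>0$ and $(C/z)'=-(\Lambda/z)'A>0$, hence $C>0$. This gives \eqref{ind} for $i=1$.

Assume \eqref{ind} for some odd $i$. In the following quadrant II take $\sigma=2P_i+2Y$. There $P\le P_i\le\frac12$, $0\le Y<1$ and $w\ge0$, and $w'\ge1$ by \eqref{w}. So \eqref{c1} holds, and $\sigma\ge\Lambda$.

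If $i<j$, let $c\in[0,2P_i]$ be the constant of Lemma \ref{l:amp}, and take $\sigma=c+2Y$ in III. Part (a) of that lemma gives $w'>0$ and \eqref{c1}. Thus $A>0$ and $zB>cA\ge0$ at $x_{i+1}$. If $i+1<j$, take $\sigma=c$ on $[x_{i+1},x_{i+2}]$. Part (b) gives $w'>0$, \eqref{c2} and $c\ge2P_{i+2}$. So \eqref{ind} holds for $i+2$.

\textbf{3. The last arc.} Let $j$ be odd. On $[x_j,\infty)$ we have $A>0$ and $B-(\Lambda/z)A\ge C/z>0$. For large $x$,
\[
z(\Lambda/z)'=2P'+(2Y-1)P-h<0,
\]
because $P'\le0$, $P\to0$ and $h$ has a positive limit. So $B-(\Lambda/z)A$ eventually increases, and $B$ is bounded below by a positive constant. Now $(\psi/h)'=-B/(\rho h^2)$ gives \eqref{grow}.

Let $j$ be even. At $x_j$ we have $A,B>0$ and $h=0$, so $\psi P>0$ by \eqref{AB}. While $\psi P>0$ the function $A$ increases, and $(\psi/P)'=-A/(\rho P^2)$. Hence $\psi$ has a first zero $\hat x>x_j$, with $\psi'(\hat x)>0$. The Wronskian $\rho(\psi Y'-\psi'Y)=-\rho Y^2(\psi/Y)'$ is positive at $\hat x$, and its derivative $\rho\psi Y(P+\kappa Y)$ is positive while $\psi>0$. So $\psi>0$ on $(\hat x,\infty)$, and \eqref{grow} holds.

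Where $A>0$, the quotient $\psi/P$ is strictly decreasing, with a pole at each zero of $P$. It starts from $1/a$ at $-\infty$. In both cases, then, $\psi$ has exactly one zero in each of the $j$ nodal intervals of $P$.
\end{proof}

\subsection{Comparison with neighbouring solutions}

For $a>a_1$, let $m(a)$ be the number of zeros of $P$ in $(-\infty,X(a))$. If $X(a)<\infty$, then $G$ or $u$ vanishes transversally at $X(a)$, and $P\neq0$ there; see \eqref{exit}. So the set $\{a>a_1:X(a)<\infty\}$ is open, and $m$ is locally constant on it.

\begin{lemma}\label{l:jump}
Let $a_*$ give a decreasing profile with $j$ intersections, and suppose that $d\le9$ or $j=1$. If $a>a_1$ is close to $a_*$ and $a\ne a_*$, then $X(a)<\infty$. Moreover, $m(a)=j-1$ if $a<a_*$, and $m(a)=j$ if $a>a_*$.
\end{lemma}

\begin{proof}
Starred quantities refer to $a_*$. The difference $y=G-G_*$ solves
\[
y''+(\kappa+Y-z)y'+\big(P_*+\kappa(1+Y+Y_*)\big)y=0 .
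\]
By \eqref{grow}, there is $x_0>x_j$ at which $\psi Y_*<0$, $\psi'/\psi>1$ and $z>4\kappa+2+\sup|P_*|$. For $a$ near $a_*$ we have $X(a)>x_0$; if $a_*=a_1$, this uses Lemma \ref{l:kpp}(a). Also, $P$ has $j-1$ zeros before $x_0$, and $y'/y>1$ at $x_0$. The last inequality persists up to $X(a)$, since $(y'/y)'>0$ wherever $y'/y=1$. As $|y|<2$ there, $X(a)$ is finite.

If $a<a_*$, then $y$ and $y'$ have the sign of $P_*$ after $x_0$, so $P$ has no further zero.

If $a>a_*$, they have the opposite sign. Until $P$ vanishes, we then have $|Y|<|Y_*|$ and $|P|<|P_*|$, with the same signs. Hence $G>0$ and $Gu=1-Y^2-2P>0$. So $P$ vanishes before $X(a)$. In the next quadrant $|P|$ increases, because $z>\kappa+1$. If the orbit then crosses $Y=0$, it does so with $f=\kappa-z<-1$. By \eqref{uf} and \eqref{pP}, $f$ then decreases and $|P|$ increases up to $X(a)$. Thus $m(a)=j$.
\end{proof}

\subsection{Comparison with the singular solution for $d\ge10$}

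Let $L_0y=y''+(\kappa-z)y'+\kappa y$ be the linearization of \eqref{G} at $G=1$. Then
\[
L_0z^{-\gamma}=(\gamma^2-\kappa\gamma+\kappa)z^{-\gamma}+\gamma z^{1-\gamma}.
\]
In Liouville normal form, $L_0$ has the potential $\kappa+z/2-(\kappa-z)^2/4$, which is at most $3\kappa/2$ for $z\le\kappa$. Suppose that $y$ is positive between two of its zeros in $\{z\le\kappa\}$, and that $(L_0+c)y\ge0$ there for a constant $c\ge0$. Sturm's theorem then shows that
\begin{equation}\label{sturm}
\text{the distance in $x$ between the two zeros is at least }\pi/\sqrt{3\kappa/2+c}.
\end{equation}
We also use the energy $R^2=P^2+\kappa Y^2(1+2Y/3)$, which satisfies
\begin{equation}\label{R}
(R^2)'=-2(\kappa+Y-z)P^2 .
\end{equation}

\begin{lemma}\label{l:ten}
If $d\ge10$, no decreasing profile has $j=2$.
\end{lemma}

\begin{proof}
Suppose that one does. On $(x_1,x_2)$ we have $R\le P_1$, and $L_0Y=-Y(P+\kappa Y)$. Hence
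\begin{equation}\label{sub2}
\big(L_0+\sqrt{1+\kappa}\,P_1\big)Y\ge0\qquad\text{on }(x_1,x_2).
\end{equation}
On $(-\infty,x_1)$ the function $V=1/G-1$ is positive, decreasing and $O(1/z)$. It satisfies $L_0V=-(2p+Y)V'$, so $L_0V+2P_1V'\ge0$ by Lemma \ref{l:shape}(c).

Suppose that a function $U$ satisfies
\begin{equation}\label{sup}
U>0\ \text{ and }\ L_0U+2P_1U'<0\ \text{ for }0<z<\alpha,\qquad zU\to\infty\ \text{ as }z\to0 .
\end{equation}
Then $z_1\ge\alpha$. Otherwise $V/U$ would have a positive interior maximum on $(-\infty,x_1)$, contrary to the two differential inequalities.

\emph{Case $d\ge11$.} Here $\kappa\ge9/2$, and $\gamma^2-\kappa\gamma+\kappa=0$ has a root $\gamma\in(1,3/2]$. Put
\[
\alpha=\frac{1+\kappa-2\gamma}\gamma=\kappa-\gamma-2+\frac1\gamma\ge\kappa-\frac{17}6,\qquad U=(\alpha-z)z^{-\gamma}.
\]
Then $L_0U=-(\gamma-1)z^{2-\gamma}$, and $U'<0$ for $z<\alpha$, so \eqref{sup} holds. Since $\sqrt{1+\kappa}\,P_1\le\kappa/2$, \eqref{sturm} and \eqref{sub2} give
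\[
\pi\le\sqrt{2\kappa}\,(x_2-x_1)\le\sqrt{2\kappa}\,\log\frac\kappa{\kappa-17/6}.
\]
The right-hand side decreases with $\kappa$ and equals $3\log2.7<3$ at $\kappa=9/2$. This is a contradiction.

\emph{Case $d=10$.} Here $\kappa=4$. For $\delta\ge0$ put $\beta=2+\sqrt2$, $\alpha=2-\sqrt2+\delta$ and $U_\delta=(z-\alpha)(z-\beta)/z^2$. Then
\[
L_0U_\delta=\delta(2\beta-1-z)/z .
\]
First, $z_2\le\beta$. Otherwise the Wronskian $z^4e^{-z}(YU_0'-Y'U_0)$ would be positive at $x_2$. It would increase afterwards, because $L_0Y<0$ in IV, and yet it tends to zero.

Now take $\delta=2P_1/3\le1/3$. For $z<\alpha$ we have
\[
-z^2U_\delta'=\alpha(\beta-z)+\beta(\alpha-z)\ge z(\beta-z),\qquad 2\beta-1-z<3(\beta-z).
\]
So $U_\delta$ satisfies \eqref{sup}, and $z_1\ge\alpha$. For $\alpha\le z\le\beta$,
\[
(z-\alpha)(\beta-z)\le4z-2-z^2\le\tfrac27z(5.8-z)\le\tfrac27z(2\beta-1-z).
\]
Since $2\sqrt5/7<2/3$, the function $U=-U_\delta$ satisfies $U\ge0$ and $(L_0+\sqrt5P_1)U<0$ on $[x_1,x_2]$. By \eqref{sub2}, the Wronskian $z^4e^{-z}(UY'-U'Y)$ is strictly increasing on this interval. But it is nonnegative at $x_1$ and nonpositive at $x_2$.
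\end{proof}

\section{Proofs of main results}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:class}]
The values of $a$ that give decreasing profiles form a closed subset of $[a_1,\infty)$.

(i) By Lemma \ref{l:jump} this set is discrete. List it as $a_1<a_2<\cdots$. The function $m$ is constant between consecutive elements. So if $a_i$ has $j$ intersections, then $m=j$ on $(a_i,a_{i+1})$, and $a_{i+1}$ has $j+1$ intersections. By induction, $a_j$ has $j$ intersections. If the list were finite, $m$ would be bounded. But $m(a)\to\infty$ as $a\to\infty$, by Lemma \ref{l:spiral}.

(ii) By Lemma \ref{l:jump}, $a_1$ is isolated. If there were a next element $a_2$, we would have $m=1$ on $(a_1,a_2)$. By continuity, $P$ would have at most one zero for $a=a_2$. Then $j=2$ by Lemma \ref{l:shape}(b), contrary to Lemma \ref{l:ten}.

Parts (iii) and (iv) are proved in Appendix \ref{a:non}.
\end{proof}

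\begin{proof}[Proof of Theorem \ref{t:all}]
Convergence follows from Propositions \ref{p:conv} and \ref{p:I} and Theorem \ref{t:class}(i),(ii). Moreover, locally uniformly in $\eta$,
\begin{equation}\label{bt}
(T-t)^2b_t(\eta\sqrt{T-t},t)\to\varphi_j+\tfrac12\eta(\varphi_j)_\eta=P/s .
\end{equation}
The limit has $j-1$ sign changes, and the number of sign changes of $b_t$ does not increase in time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Case (i).} Here $b_t\ge0$ by \cite[Lemma 4.4]{GP}. By the strong maximum principle, $b_t>0$ for $r<1$ and $0<t<T$, and also for $0<r<1$ and $t=T$. Lemma \ref{l:V} gives $b_t(0,t)\ge cb(0,t)^2$, so blow-up is of type I. By \eqref{bt}, $j=1$.

\emph{Case (ii).} Here $\lambda\ge4d$, and we argue as in \cite[Section 7]{GP}. The solution $U=4d/(2(d-2)(T-t)+r^2)$ is less than $\lambda$ at $r=1$, and $b-U$ has at most one sign change at each time. If $b(0,t)>U(0,t)$ at some time, then $b>U$ on $[0,1]$ at a later time $t_1$. Hence $b(\cdot,t_1)\ge U(\cdot,t_1+\delta)$ for some $\delta>0$, and by comparison $b$ blows up before $T$. This is absurd, so $(T-t)b(0,t)\le a_1$. Blow-up is of type I and $\varphi_j(0)\le a_1$, whence $j=1$.

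\emph{Almost every $\Theta$.} We regard $b$ as a function of $\lambda$ in \eqref{b1}. The derivative $V=\partial_\lambda b$ solves \eqref{lin} with $V(\cdot,0)=b_0$ and $V(1,t)=1$. So $V\ge1$, and $|b_t|\le CV$ for $t\ge t_0$. For each $c\ge0$, Lemma \ref{l:zero} shows that $(b_t-cV)(0,t)\ne0$ for $t$ near $T$. Hence $b_t(0,t)>0$ for $t$ near $T$, and the limit
\[
c_*(\lambda)=\lim_{t\to T}\frac{b_t(0,t)}{V(0,t)}\in[0,\infty)
\]
exists.

Suppose that $T(\lambda_0)<\infty$. For $\lambda\ge\lambda_0$ and $M\in\mathbb N$, let $T_M(\lambda)$ be the first time at which $b(0,t)\ge M$. It is a nonincreasing function of $\lambda$ with values in $[0,T(\lambda_0)]$. For fixed $\lambda$ we have $T_M\to T$ as $M\to\infty$. For large $M$, the implicit function theorem gives $-\partial_\lambda T_M=(V/b_t)(0,T_M)$. By Fatou's lemma,
\[
\int_{\lambda_0}^\infty\frac{d\lambda}{c_*(\lambda)}\le\liminf_{M\to\infty}\int_{\lambda_0}^\infty(-\partial_\lambda T_M)\,d\lambda\le T(\lambda_0).
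\]
Thus $c_*(\lambda)>0$ for almost every $\lambda$ with $T(\lambda)<\infty$.

Fix such a $\lambda$. By Lemma \ref{l:V}, $b_t(0,t)\ge\frac12c_*V(0,t)\ge cb(0,t)^2$ for $t$ near $T$. So blow-up is of type I, with some profile $\varphi_j$. The positive function $\hat V=(T-t)^2V(\eta\sqrt{T-t},t)$ solves a linear parabolic equation in $(\eta,\tau)$ whose coefficients converge as $\tau\to\infty$. By \eqref{bt}, $\hat V(0,\tau)\to\varphi_j(0)/c_*$. By Harnack's inequality and interior estimates, a sequence of time translates of $\hat V$ converges to a solution $\hat V_\infty\ge0$ of the limiting equation.

The function $P/s-c_*\hat V_\infty$ solves the same equation and vanishes at $\eta=0$ for all $\tau$. It is therefore zero. Hence $P\ge0$ and $j=1$.
\end{proof}

Theorem \ref{t:spec} is proved in Appendix \ref{a:spec}.

\appendix
\section{Appendix: The amplitude estimate}

\begin{lemma}\label{l:amp}
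Let $3\le d\le9$, consider a decreasing profile, and let $i<j$ be odd. There is $c\in[0,2P_i]$ with the following properties.
\begin{enumerate}
\item[(a)] $1+\kappa w(1+w)+Yw>c$ on the part of $(x_i,x_{i+1}]$ where $P<0$.
\item[(b)] If $i+1<j$, then $c\ge2P_{i+2}$, and both $w'>0$ and \eqref{c2} hold on $[x_{i+1},x_{i+2}]$ wherever $P\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{1. Quadrant III.} By \eqref{R}, $R$ decreases on $[x_i,x_{i+1}]$. So $R\le\frac12$ and $Y\le1/(2\sqrt\kappa)$ there. Let $R_*\le\frac12$ be an upper bound for $R$ in III. Since $|P|\ge Y/|w|$, we have $R_*^2\ge Y^2(\kappa+w^{-2})\ge2\sqrt\kappa\,Y^2/|w|$. Hence $Y|w|\le\epsilon(w^2+|w|/\sqrt\kappa)$ with $\epsilon=R_*/\sqrt8$, and
\begin{equation}\label{mu}
1+\kappa w(1+w)+Yw\ge\mu:=1-\frac{(\kappa+\epsilon/\sqrt\kappa)^2}{4(\kappa-\epsilon)} .
\end{equation}
With $R_*=\frac12$ we get $\mu>0.02$ for $\kappa=\frac12,1,\dots,\frac72$. So $c=0$ works if $i+1=j$.

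Assume from now on that $i+1<j$. Let $-M$ be the minimum of $Y$ on $[x_{i+1},x_{i+2}]$, attained at $x_*$. We take
\[
c=-2\sqrt\kappa\,\log(1-M).
\]

\textbf{2. Location of the zeros.} On $(x_{i+1},x_{i+2})$ the function $y=-\log G$ is positive, and
\[
L_0y=p^2+pY+\kappa(Y-\log G)\ge(p+Y/2)^2\ge0 .
\]
By \eqref{sturm}, $z_{i+1}\le Z:=\kappa\exp(-\pi/\sqrt{3\kappa/2})$.

On $[x_*,x_{i+2}]$ we have $y'\le0$ and $z\le\kappa$, so $y''+\kappa y\ge0$. Hence $y'^2+\kappa y^2\le\kappa y(x_*)^2$ there. This gives $2P_{i+2}\le c$ and $x_{i+2}-x_*\ge\pi/(2\sqrt\kappa)$. In particular, $z\le0.44\kappa$ for $x\le x_*$.

\textbf{3. Decay.} Put $\xi=Y\sqrt{1+2Y/3}$. For $Y\ge0$ we have $\sqrt G\le d\xi/dY\le1+2Y/3$. With $\int(d\xi/dY)\,dx$ as independent variable, \eqref{G} becomes
\[
\dot\xi=P,\qquad\dot P=-\beta P-\kappa\xi,\qquad\beta=\frac{\kappa+Y-z}{d\xi/dY}.
\]
On $[x_i,x_{i+1}]$ we have $\beta\le(\kappa+Y)/\sqrt G<2\sqrt\kappa$, and
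\[
\beta\ge\frac{\kappa-Z+Y}{1+2Y/3}\ge2\sqrt\kappa\,\zeta,
\]
with $\zeta$ as in the table below. It suffices to check the last inequality at $Y=0$ and $Y=1/(2\sqrt\kappa)$.

Write $P=R\cos\alpha$ and $\sqrt\kappa\,\xi=R\sin\alpha$. Then $\alpha$ increases from $0$ to $\pi$, and
\[
\frac{d\log R}{d\alpha}=-\frac{\beta\cos^2\alpha}{\sqrt\kappa+\beta\sin\alpha\cos\alpha}.
\]
The right-hand side is nonincreasing in $\beta$, so we may compare with the linear oscillator with constant damping $2\sqrt\kappa\,\zeta$. With $\gamma=\zeta/\sqrt{1-\zeta^2}$, this gives
\[
R\le\tfrac12e^{-\gamma\arccos\zeta}\ \text{ in III},\qquad P_{i+1}\le P_ie^{-\pi\gamma}\le\tfrac12e^{-\pi\gamma}.
\]

On $[x_{i+1},x_*]$, step 2 and \eqref{R} show that $R$ is nonincreasing as long as $Y\ge-0.28$. Since $P_{i+1}/\sqrt\kappa\le0.228$, the function $Y$ stays above $-0.25$. Therefore
\[
M\sqrt{1-2M/3}\le\frac{P_{i+1}}{\sqrt\kappa},\qquad c\le2P_{i+1}\,\frac{-\log(1-M)}{M\sqrt{1-2M/3}} ,
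\]
and the last fraction increases with $M$. These formulas and \eqref{mu} give, from left to right, the following bounds.
\[
\begin{array}{c|cccccc}
d&\zeta&R_*&P_{i+1}\le&M\le&c\le&\mu\ge\\\hline
3&0.34&0.33&0.161&0.25&0.41&0.70\\
4,5,6,7&0.46&0.29&0.099&0.11&0.22&0.31\\
8&0.60&0.25&0.048&0.03&0.10&0.20\\
9&0.65&0.24&0.0341&0.02&0.07&0.079
\end{array}
\]
In each row $c<\mu<1-\kappa/4$, which proves (a). Also $c\le2\cdot1.27\cdot0.33\,P_i<2P_i$.

\textbf{4. Quadrants IV and I.} We have $\Lambda=P(2+w)$ and
\[
J+\Lambda=1+\kappa w(1+w)+(2+w)(Y+P),\qquad Y+P=p(w+G).
\]

In IV, \eqref{w} and \eqref{IV} give $w'\ge1-2M>0$, and $\Lambda zw\le0$. Moreover $|P|\le P_{i+1}$ and $|Y|\le\min(M,\frac43P_{i+1}w)$. So
\[
J+\Lambda\ge1-2P_{i+1}+\kappa w^2+\big(\kappa-M-\tfrac{11}3P_{i+1}\big)w\ge0.678+\tfrac12w^2-0.35w>0.6>c ,
\]
and \eqref{c2} holds.

In I we have $w'\ge J\ge1-\kappa/4-2M>0$. For \eqref{c2} there are three ranges.
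\begin{itemize}
\item If $-G\le w\le0$, then $\Lambda zw\le0$ and $J+\Lambda\ge1-\kappa/4>c$.
\item If $-2\le w\le-G$, then $\Lambda zw\le0$ and $J+\Lambda\ge1-(\kappa+\frac54)M>0.56>c$.
\item If $w<-2$, then $J+\Lambda-c\ge\kappa|w|(|w|-1)$, while $\Lambda zw=z|h|(|w|-2)\le\kappa M(|w|-2)$ and $M\le c$.
\end{itemize}
This proves (b).
\end{proof}

\section{Appendix: Non-monotone profiles}\label{a:non}

Where $P>0$ and $u<0$, put $\theta=1-f/u$. By \eqref{uf},
\begin{equation}\label{th}
Gq'=p|u|\theta,\qquad p'=-p\,(1-p+|u|\theta),\qquad\theta'=(\kappa w+1)\theta-1+p(1-\theta)(1-2\theta).
\end{equation}
We first note that
\begin{equation}\label{noinc}
\text{no profile has }q<0<q'\text{ for all large }x .
\end{equation}
Otherwise $v=1/\varphi$ would be convex and decreasing in $s$, so $sq\to0$. The self-similar form of \eqref{veq} is
\[
q'=k(1-v)+|q|\big(k+1-ks+G(1-2q)\big).
\]
Since $q$ is bounded, this forces $\lim v\ge1$. Then $v>1$ and $G<s$, and the same formula gives $q'<0$ for large $s$, a contradiction.

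\begin{proof}[Proof of Theorem \ref{t:class}(iii)]
Let $\kappa\ge1$, and let $\varphi$ be a profile that is neither constant nor decreasing.

\textbf{1.} There is a point $x_0$ at which $P>0$, $u<0$ and $f<0$. If $a<a_1$, any point near $-\infty$ will do, since $\theta\to0$ there. If $a>a_1$, we take a point just after $X(a)$, by \eqref{exit}.

In I the system \eqref{uf} is cooperative, so $u$ and $f$ stay negative. The orbit therefore reaches a point with $P>0$, $Y\ge0$ and $f<0$, and there $z>\kappa$. If $P$ vanished later, the orbit would enter IV with $f+Y=\kappa-z<0$, contrary to \eqref{IV}. So $P>0$ on $[x_0,\infty)$.

Next, $u<0$ on $[x_0,\infty)$. Indeed, at a first zero of $u$ we would have $q'>0$, by uniqueness for \eqref{q}, contrary to Lemma \ref{l:kpp}(a).

Finally, $\theta\le1$ at all points of $[x_0,\infty)$ where $Y\ge0$. Otherwise $f>0$ at such a point, and $f'\ge(\kappa w+1)f=(f+z+1-\kappa)f$ would make $f$ blow up at finite $x$.

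\textbf{2.} Let $c=1$ where $Y<0$ and $c=\kappa$ where $Y\ge0$. Define the continuous functions
\[
K=cY-2-p,\qquad\Gamma=\theta K+p-1 ,
\]
and put $S=(1-p)(cw+3)+p+2p\theta$. Using \eqref{th} and $|u|=G-2(1-p)$, we find
\begin{align}
\theta'&=\Gamma+\theta\big(S+(\kappa-c)w\big),\label{th2}\\
\Gamma'&=(K+S)\Gamma+(\kappa-c)w\theta K+(c-1)pG\theta+(cw+3)(1-p)^2+5p(1-p)\theta+p|u|\theta^2 .\notag
\end{align}
Substituting $1-p=\theta K-\Gamma$ in the terms quadratic in $(1-p,\theta)$ gives $\Gamma'=\gamma\Gamma+F$, where
\begin{align*}
\gamma&=K+S+(cw+3)(\Gamma-2\theta K)-5p\theta,\\
F&=(\kappa-c)w\theta K+(c-1)p\theta(G-\theta Y)+\theta^2\big[cwK^2+3(cY-2)^2+p\big].
\end{align*}
If $Y\ge0$ and $0<\theta\le1$, then clearly $F>0$. If $Y<0$, $\theta>0$ and $p\ge1$, then again $F>0$, because $wK>0$ and
\[
|w|K^2=\frac{|Y|}p\,(2+|Y|+p)^2<p+3(2+|Y|)^2 .
\]
When $Y<0$ and $\theta>0$, the condition $p\ge1$ follows from $\Gamma\ge0$. So by \eqref{th2}, once $\theta$ and $\Gamma$ are both positive, they remain so.

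\textbf{3.} They do become positive. If $a<1$, then $p>1$ and $\theta>0$ near $-\infty$, by \eqref{q}, so $F>0$ there. Since $\gamma\to-3$ and $\Gamma\to0$ as $x\to-\infty$, integration from $-\infty$ gives $\Gamma>0$ there.

If $a>1$, then $q$ becomes negative with $q'<0$, by Lemma \ref{l:kpp}(b). It cannot decrease forever, since $1/\varphi>0$. At the next zero of $q'$ we have $\theta=0$ and $\theta'=\Gamma=p-1>0$.

\textbf{4.} Thus $q'>0$ for large $x$. By \eqref{noinc}, eventually $q>0$, that is, $p<1$. Eventually also $Y>0$. Then \eqref{th2} gives $\theta'\ge S\theta\ge\theta$, contrary to $\theta\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}(iv)]
Let $\kappa=\frac12$ and $0<a<1$. Near $-\infty$ we have $P>0$ and $q<0<q'$. Let $I_1$ be the set of $a$ for which $q'$ vanishes before $P$ does. Let $I_2$ be the set for which $P$ vanishes before $q'$ does. A zero of $q'$ with $P>0$ is simple, by \eqref{q} and uniqueness. At the first zero of $P$ we have $q'=-p'/G>0$. So $I_1$ and $I_2$ are open and disjoint, and for all other $a$ we have $P>0$ and $q'>0$ everywhere.

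At $a=1$ we have $G=s$, and $y=\partial_aq$ solves $sy_{ss}+\frac12(7-s)y_s+y=0$. So $y$ is a nonzero multiple of $s^2-18s+63$, whose derivative changes sign. Hence $I_1$ contains all $a<1$ close to $1$.

We show that small $a$ are not in $I_1$. As $a\to0$, the function $\varphi/a$ tends to Kummer's function ${}_1F_1(1;\frac52;z)$, for which $p>1$ and $p/z\to1$ as $z\to\infty$. So we can fix $Z>30$ such that, for small $a$, we have $G<4$ and $p>1$ for $z\le Z$, and $p>0.8z$ at $z=Z$. While $G\le4$ and $p\ge1$, \eqref{pP} gives $p'\ge p(z-p-5)$. So $p>0.8z$ until $G=4$. Up to that point $q<0$, hence $q'>0$, and at that point $\theta\ge1-z/(2p+2)>\frac13$.

Afterwards, while $P>0$, we have $pw=Y>3$. At $\theta=\frac13$, \eqref{th} would give $3\theta'=w/2+2p/3-2>0$. So $\theta>\frac13$ while $P>0$ and $u<0$. If $u$ reaches zero first, Lemma \ref{l:kpp}(a) applies. In either case $q'>0$ as long as $P>0$, so $a\notin I_1$.

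Therefore $I_1$ has a boundary point in $(0,1)$, and this point lies in neither set. It gives a profile with $G$ increasing. This profile crosses $\varphi_S$ exactly once, since the orbit cannot stay in I. By \eqref{noinc}, the increasing function $q$ becomes positive. So $\varphi$ is not monotone, and $G<1/q$ is bounded at infinity.
\end{proof}

\section{Appendix: Linear stability of the profiles}\label{a:spec}

\begin{proof}[Proof of Theorem \ref{t:spec}]
The equation $\mathcal A_jy=\mu y$ is equivalent to $\cL(sy)=\mu z\,sy$, and the weighted norm of $y$ is a multiple of $(\int(sy)^2z\rho\,dx)^{1/2}$. For $\mu=0$ the solution that is regular at the origin is $y=\psi/s$. By \eqref{grow} its norm is infinite, so $0$ is not an eigenvalue. By Proposition \ref{p:key} it has $j$ zeros, so Sturm's oscillation theorem gives exactly $j$ positive eigenvalues. Since $\cL P=zP$, the function $P/s$ is an eigenfunction with eigenvalue $1$. It has $j-1$ zeros, so $1$ is the $j$th largest eigenvalue.
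\end{proof}

\end{document}
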